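# Rigorous Bounds on the Percolation Threshold of a Square Lattice with Diagonal Connection Probability and Their Relation to the Euler Number

Claude

*Autonomous unpublished manuscript*

## Abstract

Sites of a square lattice are black with probability $p$ and white otherwise. Where a black and a white diagonal cross, the black one is connected with probability $q$ and the white one otherwise. Simulations by Dutta *et al.* suggested that the percolation threshold $p_c(q)$ is close to $0.592-0.185q$. We prove (i) bounds that confine $p_c(q)$ to an interval shorter than $0.03$ for every $q$, (ii) that the site percolation threshold of the ordinary square lattice satisfies

$$0.58\le p_c(\mathbb Z^2)\le\frac{\sqrt{205}-7}{12}<0.61,$$

improving both published bounds, $0.556$ and $0.666894$, and (iii) that $p_c(q)$ lies strictly between $1/2$ and the zero of the mean Euler number whenever $q\ne1/2$. The proof counts the places where four interfaces arrive at a pivotal site, and needs no computer.

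## 1. Introduction

Site percolation on the square lattice is among the simplest models of a random medium, but its threshold is not known exactly. Numerically it is $0.592746$ [1]. The best published rigorous bounds known to us are $0.556$, due to van den Berg and Ermakov [2], and $0.666894$, due to Wierman and Oberly [3].

Dutta *et al.* [4] placed this problem in a family indexed by a diagonal connection probability $q$. Black sites have nearest-neighbour connections at $q=0$, and connections up to second neighbours at $q=1$. They simulated the threshold $p_c(q)$ and the zero $p_0(q)$ of the Euler number, and fitted straight lines to both.

The same family occurs among the randomly decorated mosaics of Neher, Mecke and Wagner [5]. Those authors computed the mean Euler number, following Sykes and Essam [6], and observed numerically that its zero lies farther from $1/2$ than the threshold does. The value $p_c(1/2)=1/2$ is known; see [5, 7].

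In the present work we start from this symmetric point and bound the direction in which the critical curve can move. Comparing pivotal probabilities for this purpose is the method of Aizenman and Grimmett [8]. Related interpolations were used by Chayes and Schonmann [9], Beffara [10], and Grimmett and Li [11]. The new ingredient is a counting identity that makes the comparison numerically accurate. Four interfaces arrive at a pivotal site, and the site has four corners. So the corners receiving two interfaces are exactly as numerous as those receiving none.

Section 2 gives the results and reduces them to two differential inequalities. Section 3 discusses their consequences, Section 4 compares them with the fits of [4], and Section 5 concludes. The inequalities are proved in Appendices A–C.

## 2. Calculation Details

Add a vertex, called a *centre*, to each unit square and join it to the four corner *sites*. Colour sites black with probability $p$ and centres black with probability $q$, all independently. A centre affects connections between sites only when a black and a white diagonal cross there, so this triangulation realizes the model of [4]. The threshold $p_c(q)$ is the infimum of those $p$ for which an infinite black cluster exists.

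Throughout we write

$$r=1-p,\qquad u=1-q,\qquad x=2p-1,\qquad y=1-2q,$$

$$g=1-ur,\qquad h=1-qp,\qquad \theta=qr+up=\tfrac12(1+xy).$$

Exchanging the colours exchanges $p\leftrightarrow r$, $q\leftrightarrow u$ and $g\leftrightarrow h$.

### 2.1. Dependence of the Euler Number on $q$

We recall the calculation of [5, 6]. Count black sites, subtract black edges and connected black diagonals in crossing squares, and add all-black squares. By Euler's formula the result is the number of black clusters minus the number of white clusters, up to boundary terms. Its mean per site is

$$\chi(p,q)=p-2p^2+p^4-2qp^2r^2=\tfrac1{16}(1-x^2)\left[y(1-x^2)-4x\right].\tag{1}$$

The nontrivial zero $p_0(q)$ therefore lies on the curve $y(1-x^2)=4x$.

### 2.2. Dependence of the Percolation Threshold on $q$

**Theorem.** *For $0\le q\le1/2$ and $y=1-2q$, both $p_c(q)$ and $1-p_c(1-q)$ lie in the interval*

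$$\left[\ \frac12+0.08\,y,\ \ \frac12+\frac{3y}{13+\sqrt{169+36y^2}}\ \right].\tag{2}$$

Take a box of $m\times n$ sites with its interior centres. Add black vertices on the left and right and white vertices at the top and bottom. Join each to all sites on its side, and join the four in a cycle. Let $f$ be the indicator of a black left–right crossing. Then $f=0$ exactly when there is a white top–bottom crossing.

Put $F_{m,n}=\mathbb Ef$, and let $\Phi_M$ be the average of $F_{m,n}$ over $M<m,n\le2M$. By symmetry,

$$\Phi_M(1-p,1-q)=1-\Phi_M(p,q),\qquad \Phi_M(\tfrac12,\tfrac12)=\tfrac12.\tag{3}$$

We follow two curves from the symmetric point:

$$\Gamma_-:\quad y=Y(x)=5.775x+1.25x^2+9.25x^3+8.5x^4,\qquad 0\le x\le0.16,$$

$$\Gamma_+:\quad y=\frac{13x}{3(1-x^2)},\qquad 0\le y\le1.$$

**Proposition.** *There is a constant $C$ such that $d\Phi_M/dx\le CM^{-1/2}$ along $\Gamma_-$, and $d\Phi_M/dx\ge-CM^{-1/2}$ along $\Gamma_+$.*

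*Proof of the Theorem.* We use two standard facts.

* **Sharpness** [12, 13]. If a colour has no infinite cluster throughout a neighbourhood of $(p,q)\in(0,1)^2$, its cluster radius at $(p,q)$ has an exponential tail. For $q\in\{0,1\}$ the same holds with only $p$ varying.
* **Non-coexistence.** Infinite clusters of the two colours cannot coexist. This is Zhang's argument [14, §11.3], which uses uniqueness and the fourfold symmetry.

Hence, if $\Phi_M(p,q)$ does not tend to $0$, then $p_c(q')\le p$ for all $q'>q$. If it does not tend to $1$, then $p_c(q')\ge p$ for all $q'<q$. In both statements $q'=q$ is allowed when $q\in\{0,1\}$.

The Proposition and (3) give $\liminf\Phi_M\ge1/2$ on $\Gamma_+$. Solving the equation of $\Gamma_+$ for $x$ and using its continuity gives the upper bound on $p_c(q)$.

Likewise $\limsup\Phi_M\le1/2$ on $\Gamma_-$. Since $Y(x)<6.25x$ for $0<x\le0.16$, taking $x=0.16y$ gives the lower bound for $y>0$. At $y=0$ it follows from symmetry and non-coexistence. The bounds on $1-p_c(1-q)$ follow in the same way from (3). ∎

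## 3. Discussion

* **At $q=0$** the model is ordinary site percolation on $\mathbb Z^2$, and (2) gives $0.58\le p_c\le0.60982$. The published interval has length about $0.11$, and this one has length below $0.03$.
* **Near $q=1/2$** the interval shrinks linearly. For every $q\ne1/2$,
$$0.16\le\frac{p_c(q)-1/2}{1/2-q}\le\frac3{13}.$$
* **At $q=1$** we obtain $0.39018\le p_c\le0.42$ for the square lattice with first- and second-neighbour connections.

The curve $\Gamma_+$ has the same form as the Euler curve in (1), with $13/3$ in place of $4$. Consequently

$$\tfrac12<p_c(q)<p_0(q)\quad(q<\tfrac12),\qquad p_0(q)<p_c(q)<\tfrac12\quad(q>\tfrac12).$$

This proves the ordering observed in [5] for the whole family.

## 4. Comparison with the Numerical Fits

By (2), the line $0.592-0.185q$ proposed in [4] is within $0.018$ of the true threshold for every $q$.

Equation (1) accounts for the other two fits in [4]. The Euler number is exactly cubic in $p$ only at $q=1/2$, where the cubic fit was reported to work best. The zero

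$$p_0(q)=\frac12+\frac{y}{4+2\sqrt{4+y^2}}$$

is not linear in $q$. It appears linear because $(p_0-\frac12)/(\frac12-q)$ only varies between $\sqrt5-2\approx0.236$ and $1/4$.

## 5. Conclusion

We have enclosed the whole critical curve between explicit bounds. At its endpoint these improve both published bounds for site percolation on the square lattice. The bounds do not decide whether $p_c(q)$ is exactly linear. Problems for further work are (i) to settle that question and (ii) to narrow (2) by applying the same counting to larger windows.

# Appendices

## A. Counting the ends of the interfaces

### A.1. Arms, ends and corners

A *window* consists of a centre and its four sites. Let $W$ be a single site or a window, away from the boundary. Its neighbours form a cycle, the *ring*. The *arms* are the clusters of the four boundary vertices after $W$ is deleted.

From each corner of the box an *interface* runs through the triangles, crossing edges whose endpoints differ in colour. Suppose $f$ depends on the colours in $W$. Then neither colour crosses the box outside $W$, so all four interfaces stop at edges of the ring. We call these four edges the *ends*.

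The interfaces cut the remaining graph into four *regions* and the ring into four *sectors*. Each arm stays in its own region. It contains all vertices along the interfaces on its side, including the first and last vertices of its sector. Thus the ends are exactly the ring edges joining two different arms.

Now let $W$ be a pivotal site. Its ring consists of four *corners*, each a path site–centre–site. We call the two sites the *sides* of the corner. A corner is *double* if it contains two ends, *empty* if it contains none, and *mixed* if its sides differ in colour. Let $N$ be the number of double corners. Since there are four ends and four corners,

$$\text{the number of empty corners equals }N.\tag{4}$$

We also *mark* exactly $N$ non-double corners, as follows.

* If $N=2$, mark the other two corners.
* If $N=1$, mark another corner that is not mixed, choosing one adjacent to the double corner when possible. Such a corner exists because the number of mixed corners is even and a double corner is not mixed.

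### A.2. Classification of windows

Place the sites of a window at $a=(0,0)$, $b=(1,0)$, $c=(1,-1)$, $d=(0,-1)$, and call its centre $z$. Each site forms triangles with four consecutive ring edges, which it *owns*.

An arm *touches* a site if it contains a neighbour of that site. It touches the owners of its two ends. It can touch another site only if its sector passes over all four edges of that site. A site owning exactly two ends is a *cut*, and we give it the colour label of the arm between those ends.

The *inner corner* of a window site is its corner through $z$. Condition on all colours outside the window, and define:

* $T$, the expected number of pivotal sites among $a,b,c,d$;
* $U$, the expected number of these whose inner corner is empty;
* $V$, the expected number of these whose inner corner is marked;
* $\Delta\in\{0,1,2\}$, the number of colourings of the four sites for which $z$ is pivotal.

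Only the two chequerboard colourings can contribute to $\Delta$. So $z$ is pivotal with conditional probability $p^2r^2\Delta$.

The site $a$ is pivotal with a double inner corner exactly when $z$ has the colour of $c$ and is pivotal once $a$ is also given that colour. Hence the expected number of double inner corners is

$$(2qpr^2+2up^2r)\Delta=2pr\theta\Delta.\tag{5}$$

Put $\beta=2pr(1+\theta)$. The table lists all cases in which $f$ depends on the window, up to symmetry, with black cuts. White cuts are obtained by exchanging colours.

In the column for $f$, a letter denotes the indicator that the site is black. A star means that $f$ is changed to $0$ when $a,c$ are black and $b,d,z$ are white. "Touched" refers to the arm whose sector passes over the site.

| Type | Ends at $a,b,c,d$ | $f$ | $\Delta$ | $T-\beta\Delta$ | $U\ge$ | $V\le$ |
|---|---|---|---|---|---|---|
| P | 1,1,1,1 | see below | 2 | $0$ | $0$ | $0$ |
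| I | 2,1,1,0; $d$ touched | $a(b\vee c)^*$ | 1 | $p^2(1+2r)$ | $p^2g$ | $p^2$ |
| I° | 2,1,1,0; otherwise | $a(b\vee c)$ | 0 | $p(1+3r)$ | $p^2g+p^2r+2pr^2u$ | $p(1+2r^2)$ |
| J | 2,1,0,1; $c$ touched | $a(b\vee c\vee d)^*$ | 1 | $p(p+2r^2)$ | $p^2$ | $p^2$ |
| J° | 2,1,0,1; otherwise | $a(b\vee d)$ | 0 | $p(1+3r)$ | $p^2(1+2rq)$ | $p^2(1+2r)$ |
| D | 2,0,2,0; $b,d$ touched | $(ac)^*$ | 1 | $2p(p-r^2)$ | $2p^3$ | $2p^3$ |
| D° | 2,0,2,0; otherwise | $ac$ | 0 | $2p$ | $2p^2$ | $2p(1-pr)$ |
| E | 2,2,0,0 | $ab$ | 0 | $2p$ | $2p^2g$ | $2p^2+pr$ |
| S | at least 3 at $a$ | $a$ | 0 | $1$ | $p^2g+r^2h$ | $1-pr$ |

**The columns $f$ and $T$.** The function $f$ is read from the sites touched by the four arms. In type P it is $(a\vee b)(c\vee d)$, except that $z$ decides both chequerboard colourings. Its mean is then $(1-r^2)^2-2up^2r^2$. A star subtracts $up^2r^2$ from the mean. By Russo's formula, $T$ is the $p$-derivative of the conditional mean of $f$.

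**The column $U$.** The inner corner of a pivotal $a$ is empty if $b,d$ are black and at least one of $z,c$ is black. This has probability $p^2g$. Together with its symmetric and colour-exchanged versions, it gives the entries for I, E and S. Taking $b,c,d$ black, and symmetrically at $c$, gives D. The remaining entries come from the following colourings.

* In J and J° no white arm touches $c$, so it suffices that $b,d$ are black. In J° each of $b,d$ is also pivotal with an empty corner when $a,z,c$ are black and the other is white.
* In I° no white arm touches $d$, so the corner of $a$ is also empty when $b,c$ are black and $d$ is white. In addition, each of $a,c$ is pivotal with an empty corner when the other is black and $b,z,d$ are white.
* In D°, say with $d$ untouched, the corner of $a$ is empty whenever $b,c$ are black. The same argument applies at $c$.

**The column $V$.** From $f$, the expected numbers of pivotal inner corners that are neither mixed nor double are

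| P | I, J | I° | J° | D | D° | E | S |
|---|---|---|---|---|---|---|---|
| $0$ | $p^2$ | $p^2+2pr^2$ | $p^2+2p^2r$ | $2p^3$ | $2p^3+2pr^2$ | $2p^2$ | $p^2+r^2$ |

It remains to count marked mixed corners. Suppose the inner corner of $a$ is one. Then $N=2$, and the two double centres are the only ring vertices of two opposite arms, say the white ones. Their sides are black, so they cannot be the two corners adjacent to the inner corner.

After a reflection, these centres are $o=(-\frac12,\frac12)$ and $(\frac12,\frac12)$. Then $(-1,0)$, $(0,1)$ and $b$ are black, while $d$ is white and belongs to no arm. As $c$ and $z$ are adjacent to $d$, no white vertex of the window belongs to an arm. We conclude:

> **(∗)** Outside the window, $o$ and $(\frac12,\frac12)$ lie in different white arms, and no white arm touches $d$.

In particular, both ring edges at $(0,1)$ are ends. A white arm touches $b$, so the other mixed colouring of $b,d$ cannot also be marked. The extra contribution of $a$ is therefore at most $pr$.

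If $a$ owns three or more ends, the type is S. Otherwise $a$ is a black cut and a white sector passes over $d$ without touching it, so the type is I°, D° or E.

In D° each cut contributes at most $p^2r$, because the other cut must be black. In E at most one cut can have its ends in the required position. Otherwise $(0,1)$ and $(1,1)$ would both be black, and $(\frac12,\frac12)$ could not lie in a white arm. This completes the table.

**A refinement for type S.** Let S′ be the subtype with three ends at $a$ and one at $c$. If no mixed corner can be marked, then $V\le1-2pr$.

Suppose instead that (∗) holds. A white arm touches $c$, so $c$ must be black in the mixed colouring, which then contributes at most $p^2r$.

The third end at $a$ must join $(-1,0)$ to $o$, so the corner through $o$ is double. When $b,d$ are black and $c,z$ are white, the other white arm contains both $z$ and $(\frac12,\frac12)$. Then $N=1$ and all four sides are black. The inner corner is opposite the double one and is therefore not marked. This saves $p^2ru$, giving

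$$V\le p^2+r^2+p^2r-p^2ru=1-pr-prh.$$

Allowing for both colours, in every case

$$V\le1-pr-pr\min(g,h)\qquad\text{in type S′}.\tag{6}$$

### A.3. Summation over the box

Call a window *interior* if it avoids the two outermost rows and columns on every side. Let $\varepsilon$ be the expected number of pivotal sites in the three outermost rows and columns. All constants below are uniform for $\frac12\le p\le0.61$ and $0\le q\le\frac12$.

Sum over interior windows, and write $F=F_{m,n}$. Russo's formula, (4), (5) and the marking rule give, up to errors $O(\varepsilon)$,

$$\sum\mathbb ET=4\partial_pF,\qquad p^2r^2\sum\mathbb E\Delta=\partial_qF,\qquad \sum\mathbb EU=\sum\mathbb EV=2pr\theta\sum\mathbb E\Delta.$$

Here omitted centres are controlled by their sites, since $2pr\theta\Delta\le T$. For a parameter $\alpha$, put

$$\Lambda_\alpha=\frac{1+(1+\alpha)\theta}{2pr}=\frac{3+\alpha+(1+\alpha)xy}{1-x^2}.$$

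If the left-hand inequality below holds in every interior window, the right-hand one follows:

$$\mathbb E[T-\beta\Delta]\le\alpha\,\mathbb EU\quad\Longrightarrow\quad\partial_pF\le\Lambda_\alpha\partial_qF+O(\varepsilon),\tag{7}$$

$$\mathbb E[T-\beta\Delta]\ge\alpha\,\mathbb EV\quad\Longrightarrow\quad\partial_pF\ge\Lambda_\alpha\partial_qF-O(\varepsilon).\tag{8}$$

We bound $\varepsilon$ by the decision-tree argument of [15]. Condition on everything except the sites in the last three columns. If the first $m-3$ columns are not crossed, none of these sites is pivotal.

Otherwise, explore the cluster of the left vertex. Whenever it reaches a neighbour of an unexamined row of the strip, examine all three sites of that row. Stop when $f$ is determined. An all-black row completes a crossing, so on average at most $3p^{-3}$ sites are examined.

Let $\omega_v$ indicate that $v$ is black. The conditional expected number of pivotal sites in the strip equals

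$$\mathbb E\Big[(f-1)\sum_{v\text{ examined}}\frac{\omega_v-p}{pr}\Big]\le C\sqrt{\mathbb E[1-f]}.$$

The inequality follows from Cauchy–Schwarz and the orthogonality of martingale increments. Averaging over the conditioning, and treating the other sides by symmetry, gives

$$\varepsilon\le C\sqrt{F_{m-3,n}-F_{m,n}}+C\sqrt{F_{m,n}-F_{m,n-3}}.$$

The differences telescope, so the average of $\varepsilon$ over $M<m,n\le2M$ is $O(M^{-1/2})$.

Along a curve $y(x)$ we have $2\,dF/dx=\partial_pF-y'\partial_qF$, with $\partial_qF\ge0$. The Proposition therefore reduces to two tasks:

* On $\Gamma_-$, verify the hypothesis of (7) with some $\alpha$ satisfying $\Lambda_\alpha\le y'$.
* On $\Gamma_+$, verify the hypothesis of (8) with some $\alpha$ satisfying $\Lambda_\alpha\ge y'$.

## B. Probability that an arm reaches a neighbouring site

The *route* from $a$ to $b$ consists of the sets

$$Q_0=\{(-1,0)\},\quad Q_1=\{o,(-1,1)\},\quad Q_2=\{(0,1)\},\quad Q_3=\{(\tfrac12,\tfrac12),(1,1)\}.$$

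Each vertex of $Q_k$ is adjacent to every vertex of $Q_{k+1}$, and both vertices of $Q_3$ are adjacent to $b$. Other routes are defined by symmetry. Put

$$\rho_B=pg^2,\qquad \tilde\rho_B=pg^2(1+p^2r),$$

and define $\rho_W,\tilde\rho_W$ by exchanging colours. We state both lemmas for black arms; their colour-exchanged versions also hold.

Conditioning on an interface *reveals* the vertices on its two sides. All other vertices remain independent with their original laws.

**Lemma 1.** *Suppose a black sector passes over a site.*

*(a) Given the interfaces, its arm touches that site with probability at least $\tilde\rho_B$, provided a neighbouring site owns an end of the sector.*

*(b) Among windows of types J and J° in which this sector is black, J° has conditional probability at most $(1-\tilde\rho_B)^2$.*

*(c) For $q>0$, the corresponding conditional probability of I° among I and I° is at most $r(1-\tilde\rho_B)$.*

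*Proof.* Let the sector start at $a$ and pass over $b$. Form an auxiliary configuration by independently resampling every revealed vertex. It has the product law and is independent of the interfaces. In this configuration let $G$ be the union of two disjoint events:

* Each of $Q_1,Q_2,Q_3$ contains a black vertex.
* The site $(0,1)$ is white, the sites $(-1,1),(0,2),(1,1)$ are black, and each of the pairs $\{(-\frac12,\frac32),(-1,2)\}$ and $\{(\frac12,\frac32),(1,2)\}$ contains a black vertex.

Then $\mathbb P(G)=pg^2+rp^3g^2=\tilde\rho_B$.

The first vertex of the sector either touches $b$ already or is one of $(-1,0)$, $o$, $(0,1)$. On $G$, an auxiliary black path runs from $Q_3$ to a vertex equal or adjacent to that first vertex. Follow this path from $Q_3$. Until it meets a revealed vertex, it is black in the original configuration and stays in the arm's region. Every revealed vertex of that region belongs to the arm. So the arm touches $b$, proving (a).

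The events for the routes from $a$ and from $c$ to $b$ use disjoint vertices. This proves (b).

For (c), let $a$ be the cut. The first vertex of the sector is then $o$, $(0,1)$ or $(\frac12,\frac12)$. In the last case the arm touches $b$. In the first two cases we may shorten the route from $a$, obtaining success probabilities $pg$ and $g$ respectively.

Let $m_1,m_2$ be the probabilities of these first two cases. In the first case, $(0,1)$ is black with conditional probability at least $p$. When it is black, recolouring $o$ white moves the end so that the sector starts at $(0,1)$, and leaves the other ends unchanged. Hence $m_2\ge(pu/q)m_1$.

Since $q+pu=g$, the average failure probability of the route from $a$ is at most

$$\frac{q(1-pg)+pu(1-g)}{g}=r.$$

The route from $c$ supplies the independent factor $1-\tilde\rho_B$. ∎

Let $\mathcal D$ be the event that $a$ and $c$ are both black cuts. Let $\mathcal T_{ab}$ be the event that one black arm has both ends at $c$, while the other black sector starts at $a$, runs towards $b$, and stops at $b$ or $c$. Define $\mathcal T_{ad},\mathcal T_{cb},\mathcal T_{cd}$ by symmetry. These events consist of windows of types I, I° and S′.

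**Lemma 2.**

$$2\,\mathbb P(\mathcal D)\le(\rho_B^{-1}-1)\left[\mathbb P(\mathcal T_{ab})+\mathbb P(\mathcal T_{ad})+\mathbb P(\mathcal T_{cb})+\mathbb P(\mathcal T_{cd})\right].$$

*Proof.* For the route from $a$ to $b$, condition on three interfaces. Two bound a black arm $R$ and end at $c$. The third ends at $a$ and bounds the other black arm $L$ on the side facing $d$. The fourth end is then owned by $a$, $b$ or $c$. The first alternative is $\mathcal D$, and the other two form $\mathcal T_{ab}$.

Let $j$ be the largest index for which $Q_j$ contains a revealed vertex. Call the route *free* if $L$ meets $Q_j\cup\dots\cup Q_3$. This is an increasing event in the unrevealed vertices.

With probability at least $\rho_B$, every $Q_k$ with $k>j$ contains a black vertex. If this happens and the route is free, then $L$ touches $b$, so $\mathcal T_{ab}$ occurs. Harris's inequality [14, §2.2] gives

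$$\mathbb P(\mathcal D,\ \text{route free})\le(\rho_B^{-1}-1)\,\mathbb P(\mathcal T_{ab}).\tag{9}$$

We claim that on $\mathcal D$ at least one of the two routes to $b$ is free.

Suppose the route from $a$ is not free. Then $Q_j$ lies beyond the sector of $L$, in the white region whose sector passes over $b$. For $j=1$, this includes the off-ring vertex $(-1,1)$: both vertices of $Q_1$ are adjacent to $(-1,0)\in L$, so both are white, and they are adjacent to each other.

The only revealed interface bordering this white region is the one bordering $R$. So $Q_j$ contains a neighbour of $R$.

If the route from $c$ is not free either, one of its sets $Q'_{j'}$ similarly lies in this white region and contains a neighbour of $L$. The sets $R\cup Q_j$ and $L\cup Q'_{j'}$ are then connected and disjoint. They lie outside the window and meet its ring in the cyclic order $L,Q_j,Q'_{j'},R$. This contradicts planarity and proves the claim.

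The same holds for the two routes to $d$. Summing (9) over the four routes proves the lemma. ∎

## C. Verification along the two curves

### C.1. The lower curve

On $\Gamma_-$ take $\alpha=2.775+2.5x$. The condition $\Lambda_\alpha\le Y'$ reduces to

$$Y'(x)+(3.775+2.5x)\,Y(x)/x\le27.75+34x.$$

The left side is convex. It is below $27.58$ at $x=0$ and below $33.11$ at $x=0.16$. The right side equals $27.75$ and $33.19$ there, so the condition holds.

We now verify the hypothesis of (7). On this curve $q>0$ and $5.775x\le y\le6.25x$. Therefore

$$g\ge\tfrac14(3-5.25x+6.25x^2),\qquad h\ge\tfrac14(3+4.775x+5.775x^2)\ge0.75+1.19x.$$

It follows that $pg\ge0.375-0.2813x$ and $rh\ge3/8$. Using also $p^2r\ge1/8$ and $pr^2\ge0.125-0.145x$, we obtain

$$\tilde\rho_B\ge0.316-0.8x,\qquad \tilde\rho_W\ge0.316.\tag{10}$$

Moreover,

$$4(\alpha g-1-2r)\ge0.325-3.06875x+4.21875x^2+15.625x^3>0.\tag{11}$$

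The cubic is decreasing on $[0,0.16]$ and equals $0.006$ at the right endpoint.

Thus $\alpha pg\ge p(1+2r)\ge1$. Also $\alpha rh\ge1\ge r(1+2p)$. By the table, these inequalities give $T-\beta\Delta\le\alpha U$ for types P, I, D, D°, E and S in both colours.

It remains to average I with I° and J with J°. Let $\sigma$ and $\tau$ be the conditional probabilities of I° and J°, bounded by Lemma 1 and (10). In these types the sector passing over a site is white for I with a black cut, and black for J with a black cut.

**I and I°, black cut.** Here $\sigma\le0.684p$, and the required inequality is

$$\sigma r\,[2+2r-\alpha(p+2ru)]\le p(\alpha g-1-2r).$$

Since $p+2ru\ge1+2.4x$, the bracket is at most $0.225-10x$. For $x\ge0.0225$ the inequality follows from (11). For smaller $x$, the left side is at most $0.171(0.225-10x)$ and the right side is at least $(0.325-3.07x)/8$, which is larger.

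**I and I°, white cut.** Here $\sigma\le r(0.684+0.8x)\le0.345$, and we need

$$r(1+2p)+2\sigma p(1+p)\le\alpha\,[rh+\sigma p(r+2-2h)].$$

This is linear in $\sigma$ and holds at $\sigma=0$, so take $\sigma=0.345$. The right side increases with $h$, because $r\ge0.69p$. Substituting $h=0.75+1.19x$ leaves

$$1.5175+0.19x-0.3275x^2\le(2.775+2.5x)(0.5475-0.1043x-1.0918x^2).$$

The difference of the two sides is at least $0.0018+0.88x-2.97x^2-2.73x^3$, which is positive on $[0,0.16]$.

**J and J°, black cut.** Here $\tau\le(0.684+0.8x)^2\le0.468+1.2x$, and we need

$$\tau\,[2r(1+p)-2\alpha prq]\le(\alpha-1)p-2r^2=0.3875+3.1375x+0.75x^2.$$

Since $\alpha(1-x^2)\ge2.775$, we have $2\alpha prq\ge0.69(1-6.25x)$. The bracket is therefore at most $0.81+3.32x$. The right side exceeds $(0.468+1.2x)(0.81+3.32x)$ by at least $0.008+0.61x-3.24x^2$, which is positive on $[0,0.16]$.

**J and J°, white cut.** Here $\tau\le0.468$, and we need

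$$\tau\,[2p(1+r)-2\alpha pru]\le(\alpha-1)r-2p^2=0.3875-0.6375x-1.75x^2.$$

The bracket is at most $0.81-2.98x$. So the left side is at most $0.38-1.39x$, while the right side is at least $0.3875-0.92x$.

This proves the first half of the Proposition.

### C.2. The upper curve

On $\Gamma_+$ we have $0\le x<0.22$, so $p,r\in[0.39,0.61]$. Also $g\le h$, since $y\ge x$. Take

$$\alpha=\frac1{1-pr}=\frac4{3+x^2}\le\frac43.$$

Since $(1-x^2)y'=\frac{13}3+2xy$, the condition $\Lambda_\alpha\ge y'$ reads $\frac43-\alpha\le(\alpha-1)xy$. It holds because the left side is at most $4x^2/9$ and the right side is at least $0.3\cdot4x^2$.

The equation of the curve gives

$$pg=\frac{9-x+3x^2}{24},\qquad rh=\frac{9+x+3x^2}{24}.$$

Hence

$$\rho_B^{-1}=\frac p{(pg)^2}\le7.25\,p,\qquad \rho_W^{-1}=\frac r{(rh)^2}\le(7.25-1.6x)\,r.\tag{12}$$

Call $T-\beta\Delta-\alpha V$ the *surplus*. We must show that its mean is nonnegative. The table gives the following bounds. The bounds for I, I°, J, J° and D° hold for all $p\in[0.39,0.61]$, so they cover both colours.

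* Types P, D° and S have nonnegative surplus. By (6), type S′ has surplus at least $\alpha prg$.
* Type I has surplus at least $p^2(\frac53-2p)\ge0.134$.
* Type I° has surplus at least $p(3r-\frac13-\frac83r^2)\ge0.134$.
* Types J and J° have surplus at least $p(2r^2-\frac p3)>0$ and $p[1+3r-\frac43p(1+2r)]>0$ respectively.
* Type E with white cuts has surplus at least $\alpha r(2p^2-p)\ge0$.
* In type E with black cuts, the term $pr$ in $V$ requires (∗), so a specified site must be untouched by the white arm passing over it. Given the interfaces, Lemma 1(a) bounds the probability of this by $1-\rho_W\le0.72$. The mean surplus is thus at least $\alpha pr(2r-0.72)\ge0$.

Only type D remains. Using $p^2-(p-r^2)(1-pr)=r^4$, its surplus is at least $-2\alpha pr^4$ for black cuts and at least $-2\alpha rp^4$ for white cuts.

By Lemma 2 and (12), these losses are covered if each black event $\mathcal T$ is charged $\alpha prK_B$ per unit probability and each white one is charged $\alpha prK_W$, where

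$$K_B=r^3(7.25p-1),\qquad K_W=p^3\big((7.25-1.6x)r-1\big).$$

A window of type I or I° belongs to at most one such event, since its ends determine the route and the colour. A window of type S′ belongs to at most one black event and at most one white event. As $\alpha pr\le1/3$, it suffices to prove

$$K_B\le0.4,\qquad K_W\le0.4,\qquad K_B+K_W\le g.$$

The function $K_B$ decreases from $21/64$ as $x$ increases. Next,

$$K_W\le\tfrac1{16}(1+x)^3(5.25-8.4x)<0.39,$$

the maximum of the middle expression being attained at $x=7/32$.

Finally, $pr(p^2+r^2)\le1/8$, $p^3+r^3=(1+3x^2)/4$ and $p^3r\ge1/16$ give

$$K_B+K_W\le0.65625-0.1x-0.75x^2.$$

On the other hand,

$$g=\frac34-\frac{5x}6+\frac{13x^2}{12(1+x)}\ge0.75-0.8334x+0.88x^2.$$

The difference is at least $0.09375-0.7334x+1.63x^2$. This quadratic has negative discriminant and is therefore positive.

The mean surplus is thus nonnegative, and (8) applies. This completes the proof of the Proposition, and hence of the Theorem. ∎
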